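\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Exp}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ind}{\mathbb{I}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\df}{\triangleq}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Stationary Shocks for Asymmetric Exclusion\\ in Dimension Four and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

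\begin{document}
\maketitle

\begin{abstract}
The nearest-neighbor exclusion process on $\ZZ^d$ with a drift along one axis
is considered. For $d\ge4$ and $0<\rho<1/2$ it is shown to have extremal
stationary measures whose density passes from $\rho$ to $1-\rho$ in the
direction of the drift. The rates are arbitrary if $d\ge6$, and satisfy an
explicit bound on the asymmetry if $d=4,5$. Such measures do not exist on $\ZZ$,
and they give a negative answer to a question of Bramson and Liggett. They are
obtained from finite systems normalized at a reference site, by means of a decay
estimate for a reverse martingale. Their classification and stability
follow by monotonicity.
\end{abstract}

\section{Introduction}

Consider particles on $\ZZ$ that jump one step to the right at rate $p$ and one
step to the left at rate $q<p$, a jump being suppressed if its target is
occupied. The Bernoulli product measure $\nu_\alpha$ of density $\alpha$ is
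stationary, and carries the current
\begin{equation*}
f(\alpha)\df(p-q)\,\alpha(1-\alpha)\,.
\end{equation*}
Since $f(\rho)=f(1-\rho)$, the conservation law
$\partial_tu+\partial_xf(u)=0$ has a standing shock with density $\rho<1/2$ on
the left and $1-\rho$ on the right. See \cite{Lig85} for background.

It is natural to look for a stationary measure of the particle system with this
profile. For $\rho>0$ there is none. Density fluctuations arrive from both sides
and make the shock wander. The process started from the step profile converges to
$\frac12(\nu_\rho+\nu_{1-\rho})$ \cite{ABL}, and the shock is stationary only
when seen from a randomly moving site \cite{FKS}. In fact, an extremal stationary
measure is either some $\nu_\alpha$ or has asymptotic densities $0$ and $1$
\cite{Lig76}. Bramson, Liggett and Mountford \cite{BLM} extended this to all
irreducible jump kernels on $\ZZ$ with a finite mean.

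Bramson and Liggett \cite{BL} began the corresponding theory on $\ZZ^d$. They
call a measure \emph{$v$-homogeneous} if it is invariant in the directions
orthogonal to $v$, and \emph{$v$-profile} if in addition its density tends to $0$
in the direction $-v$ and to $1$ in the direction $v$. They determined the
stationary product measures, and proved uniqueness and convergence theorems for
profile measures. They asked whether every inhomogeneous extremal stationary
measure is $v$-homogeneous, and whether it is $v$-profile, for some $v$. These
are the questions labeled (BL1) and (BL2) by Amir, Bahadoran, Busani and Saada
\cite{ABBS}, who obtained positive answers for certain systems with finitely
many lanes. The fluctuations of shocks on $\ZZ^2$ were studied, non-rigorously,
in \cite{ACJL}. We know of no earlier construction on $\ZZ^d$ of an inhomogeneous
extremal stationary measure whose density stays away from $0$ and $1$.

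In this paper we construct such measures in every dimension $d\ge4$, so the
answer to (BL2) is negative. We also show that the extremal shocks with given
asymptotic densities form a totally ordered one-parameter family, and that this
family is attracting.

The method is taken from the work of Arapostathis and Borkar \cite{AB} on
relative value iteration for controlled diffusions. There, a monotone evolution
has a totally ordered line of equilibria, and its equation contains an unknown
constant. A normalization at one reference point removes both indeterminacies.
Convergence is then proved by evaluating the solution backward in time along a
stationary process and appealing to reverse martingale theory. Here the line of
equilibria is the family of shocks, and the unknown constant is a reservoir
density. The new difficulty is that the ergodicity of the stationary process,
which is available from the outset in \cite{AB}, is now the main thing to prove.
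We obtain it by estimating the increments of the reverse martingale uniformly in
the size of the system.

Section~\ref{S2} introduces the model and the normalized finite systems, and
states the results. Section~\ref{S3} gives an ordering lemma, illustrates the
martingale estimate in the simple case $d\ge6$, and collects some consequences of
entropy production. The proofs are completed in Section~\ref{S4}, and
Section~\ref{S5} lists some questions that remain.

\section{Problem statement}\label{S2}

\subsection{The model}

Let $n\df d-1$, and write sites as $z=(x,y)\in\ZZ\times\ZZ^n$. Let $e$ be the
first unit vector and $z'\df z+e$. A \emph{layer} is a set of sites with $x$
fixed, and a \emph{column} is one with $y$ fixed. Bonds and shifts parallel to
$e$ are called \emph{longitudinal}, and those orthogonal to $e$
\emph{transversal}. Fix
\begin{equation*}
p>q>0\,,\qquad\kappa>0\,,\qquad\gamma\df p-q\,,\qquad
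\kappa_0\df\min\{q,\kappa\}\,.
\end{equation*}
A particle attempts a jump by $e$ at rate $p$, by $-e$ at rate $q$, and to each
of its other $2n$ neighbors at rate $\kappa$. This defines a Feller process on
$\{0,1\}^{\ZZ^d}$, whose semigroup is denoted by $S(t)$.

We realize the process with independent Poisson clocks. Each longitudinal bond
has two clocks, of rates $p$ and $q$, for the two jumps across it. Each
transversal bond has one clock of rate $\kappa$, which exchanges the contents of
its endpoints. Two copies $\eta_t$, $\xi_t$ driven by the same clocks are said to
be \emph{coupled}. A site is a positive (negative) \emph{discrepancy} if
$\eta>\xi$ ($\eta<\xi$) there. Discrepancies move, and opposite ones may
annihilate, but they are never created. In particular the coupling preserves
order. For measures, $\le$ denotes stochastic order.

\subsection{Stationary shocks}

Let $\cI$ be the set of stationary probability measures, and $\cI^\perp$ the set
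of those that are invariant under transversal shifts. Let $\tau^x\mu$ denote
$\mu$ as seen from $(x,0)$, and let $u_\mu(x)\df\mu\{\eta(x,0)=1\}$. We say that
$\mu$ has \emph{ends} $(\alpha_-,\alpha_+)$ if $\tau^x\mu\to\nu_{\alpha_\pm}$
weakly as $x\to\pm\infty$.

Fix $\rho\in(0,1/2)$. A \emph{$\rho$-shock} is a measure in $\cI^\perp$ with ends
$(\rho,1-\rho)$. The following hypothesis is in force throughout.

\begin{assumption}\label{A1}
Either $d\ge6$, or $d\in\{4,5\}$ and $p-q\le\min\{q,\kappa\}$.
\end{assumption}

For example, $p=2$ and $q=\kappa=1$ are allowed in every dimension $d\ge4$.

\subsection{The relative scheme}

Let $\Lambda\df\{-L,\dotsc,L\}\times(\ZZ/N\ZZ)^n$, where $N=N(L)\ge L\ge3$ is a
large integer specified in Section~\ref{S3.2}. As in \cite{Lig75}, we attach
reservoirs of densities $\lambda_\pm\in[\rho,1-\rho]$. The sites of layer $-L$
are filled at rate $p\lambda_-$ and emptied at rate $q(1-\lambda_-)$. Those of
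layer $L$ are filled at rate $q\lambda_+$ and emptied at rate $p(1-\lambda_+)$.
This gives an irreducible finite chain with generator $\cL$ and semigroup
$S_L(t)$.

Its stationary law $\mu$ is invariant under transversal shifts and continuous in
$\lambda_\pm$. It equals $\nu_\alpha$ when $\lambda_-=\lambda_+=\alpha$. Since the
dynamics is monotone in the reservoir densities,
\begin{equation}\label{E-sand}
\nu_\rho\le\mu\le\nu_{1-\rho}\,.
\end{equation}
Let $(\lambda_-,\lambda_+)$ move along the two segments
$(\rho,\rho)\to(\rho,1-\rho)\to(1-\rho,1-\rho)$. Then $u_\mu(0)$ moves
continuously from $\rho$ to $1-\rho$. Given $r\in(\rho,1-\rho)$, we choose a point
of this path at which
\begin{equation}\label{E-pin}
u_\mu(0)=r\,,
\end{equation}
and denote the corresponding stationary law by $\mu_{L,r}$.

By stationarity the mean current is the same on all longitudinal bonds:
\begin{equation}\label{E-J}
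J=\gamma\Exp\bigl[\eta(z)(1-\eta(z'))\bigr]+q\Exp\bigl[\eta(z)-\eta(z')\bigr]\,.
\end{equation}
It also equals $p\lambda_-(1-u_\mu(-L))-q(1-\lambda_-)u_\mu(-L)$ and
$p(1-\lambda_+)u_\mu(L)-q\lambda_+(1-u_\mu(L))$. On our path either
$\lambda_-=\rho$ or $\lambda_+=1-\rho$, so \eqref{E-sand} gives
\begin{equation}\label{E-Jb}
J\le f(\rho)\,.
\end{equation}
We regard $\mu_{L,r}$ as a measure on $\{0,1\}^{\ZZ^d}$ by extending
configurations periodically in $y$, and by zero for $\abs{x}>L$.

Our main result is the following.

\begin{theorem}\label{Tmain}
For each $r\in(\rho,1-\rho)$, the measures $\mu_{L,r}$ converge weakly as
$L\to\infty$. Their limits $\mu_r$ have the following properties.
\begin{enumerate}
\item[\textup{(i)}]
$\mu_r$ is a $\rho$-shock, it is an extreme point of $\cI$, and
$\nu_\rho\le\mu_r\le\nu_{1-\rho}$.
\item[\textup{(ii)}]
The map $r\mapsto\mu_r$ is continuous and strictly increasing. Its range contains
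every $\rho$-shock that is extreme in $\cI^\perp$.
\item[\textup{(iii)}]
For each local function $F$ there is a constant $C_F$ such that
$\Var_{\mu_r}(S(t)F)\le C_F\,t^{-1/50}$ for $t\ge1$.
\end{enumerate}
\end{theorem}

By (i), $\mu_r$ is an inhomogeneous extremal stationary measure which is not
$v$-profile for any $v$. The second result concerns stability.

\begin{theorem}\label{Tconv}
Let $\mu^0$ be invariant and ergodic under transversal shifts, and suppose that
$\mu_{r_1}\le\mu^0\le\mu_{r_2}$ for some $r_1,r_2$. Then
$\mu^0S(t)\to\mu_r$ as $t\to\infty$, where $r$ is the unique solution of
$\sum_x\bigl(u_{\mu^0}(x)-u_{\mu_r}(x)\bigr)=0$.
\end{theorem}

Conditions \eqref{E-pin} and \eqref{E-Jb} prevent a limit of $\mu_{L,r}$ from
being a Bernoulli measure. They still allow a mixture of $\nu_\rho$ and
$\nu_{1-\rho}$, and the main task is to exclude this. It is done in
Theorem~\ref{Tdecay}.

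\begin{remark}\label{R-dim}
Heuristically, the position of the shock solves a heat equation in $d-1$
dimensions driven by white noise. Its variance should then stay bounded exactly
when $d\ge4$. We do not prove the absence of $\rho$-shocks for $d=2,3$, and this
heuristic is not used below.
\end{remark}

\section{Preliminaries}\label{S3}

\subsection{A result on ordering}

The arguments of this subsection follow the coupling method of \cite{Lig76};
compare \cite[Section~6]{BL}. Let $\tilde\mu$ be stationary for the coupled
process and invariant under transversal shifts. For $z=(x,0)$ and $b=\{z,z'\}$
define
\begin{equation*}
\phi(x)\df-\int\tilde\cL_b\,\Ind\{\eta(z)>\xi(z)\}\,\D\tilde\mu\,,
\end{equation*}
where $\tilde\cL_b$ is the part of the coupled generator that belongs to $b$.

\begin{lemma}\label{L-order}
\textup{(a)} The function $\phi$ is nonincreasing. If it is constant, then
$\tilde\mu$-a.s.\ either $\eta\le\xi$ or $\eta\ge\xi$.

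\textup{(b)} Let $\mu$, $\mu'$ be extreme points of $\cI^\perp$ with ends
$(\alpha_-,\alpha_+)$ and $(\alpha'_-,\alpha'_+)$, and let
\begin{equation*}
\phi_\pm\df\bigl(f(\alpha_\pm)-f(\alpha'_\pm)\bigr)\,
\Ind\{\alpha_\pm>\alpha'_\pm\}\,.
\end{equation*}
Then $\phi_-\ge\phi_+$. If $\phi_-=\phi_+$, then $\mu\le\mu'$ or $\mu\ge\mu'$. If
in addition $u_\mu(0)=u_{\mu'}(0)$, then $\mu=\mu'$.
\end{lemma}

\begin{proof}
(a) Let $k(x)$ be the probability of opposite discrepancies at $z$ and $z'$.
Either clock of $b$ annihilates such a pair. In all other cases these clocks
conserve the number of positive discrepancies on $b$. Apply stationarity to
$\Ind\{\eta(z')>\xi(z')\}$. The transversal bonds contribute nothing, by shift
invariance, and we obtain $\phi(x+1)=\phi(x)-(p+q)k(x)$.

Suppose that a pair $(\eta,\xi)$ has two opposite discrepancies. If they lie in
different layers, transversal exchanges bring them to one column. That column
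then contains two opposite discrepancies with none between them, and longitudinal
clocks make these adjacent. If they lie in the same layer, either the right
neighbor of the first is a discrepancy, or the first can be moved there. Either
way we are back in the previous case. Each such sequence of rings has positive
probability. By stationarity, $k\equiv0$ therefore forces the pair to be ordered
a.s.

(b) Take for $\tilde\mu$ a limit of time averages of the coupled process started
from $\mu\times\mu'$. Since $\phi$ is bounded and monotone, it is constant for
every limit point of $\tau^x\tilde\mu$ as $x\to\pm\infty$. By (a) such a limit
point is carried by ordered pairs. Its marginals are Bernoulli, so the ergodic
theorem within a layer shows that $\eta\ge\xi$ if $\alpha_\pm>\alpha'_\pm$, and
$\eta\le\xi$ otherwise. Hence $\phi(\pm\infty)=\phi_\pm$, and $\phi_-\ge\phi_+$.

If equality holds, then by (a) one of the two orders, say $\eta\le\xi$, has
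positive probability. This event is absorbing and shift invariant, so
conditioning on it preserves stationarity and shift invariance. By extremality it
also preserves the marginals. Thus $\mu\le\mu'$. A discrepancy moves to a
longitudinal neighbor that is not a discrepancy at rate at least $q$. By
stationarity, if one layer is a.s.\ free of discrepancies, so are the adjacent
layers. This gives the last assertion.
\end{proof}

\subsection{The case of dimension six and higher}\label{S3.2}

Until the end of the proof of Theorem~\ref{Tdecay} we work in $\Lambda$ with
$\mu=\mu_{L,r}$. Let $F$ satisfy $\abs{F}\le1$ and depend only on the sites within
distance $k_0$ of some $z_0=(x_0,y_0)$. The letter $C$ denotes constants that
depend only on $d,p,q,\kappa,\rho$ and $k_0$. In particular they do not depend on
$L$, $r$ or $z_0$.

Let $g_s\df S_L(s)F$, and let $\{\eta_t,\ t\in\mathbb{R}\}$ be the stationary
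process. Then
\begin{equation*}
M_s\df g_s(\eta_{-s})=\Exp\bigl[F(\eta_0)\mid\eta_t,\ t\le-s\bigr]
\end{equation*}
is a reverse martingale, and
\begin{equation}\label{E-mart}
\Exp\bigl[(M_T-M_{2T})^2\bigr]=\Var_\mu(g_T)-\Var_\mu(g_{2T})
=\int_T^{2T}\cD(g_s)\,\D s\,.
\end{equation}
Here $\cD(g)\df\sum_{\eta,\zeta}\mu(\eta)c(\eta,\zeta)(g(\zeta)-g(\eta))^2$, and
$c$ denotes the jump rates. We seek the estimate
\begin{equation}\label{E-key}
\Exp\bigl[(M_T-M_{2T})^2\bigr]\le C\,T^{-1/50}\,,\qquad1\le T\le N^2\,.
\end{equation}

Let $D_zg(\eta)\df g(\eta)-g(\eta^{z,0})$, where $\eta^{z,0}$ is $\eta$ with the
site $z$ emptied. If $\eta(z)=1$, the coupled processes started from $\eta$ and
$\eta^{z,0}$ have a single discrepancy until a reservoir removes it. Thus
$\abs{D_zg_s}$ is at most twice the probability that at time $s$ this discrepancy
lies within distance $k_0$ of $z_0$.

The discrepancy moves to the right at rate at least $q$, to the left at rate at
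most $p$, and is removed from layer $L$ at rate at least $q$. It is therefore
removed within unit time with probability at least some $\epsilon_L>0$, which
does not depend on $N$ or $\lambda_\pm$. We choose $N(L)$ so that
$2\abs{\Lambda}(1-\epsilon_L)^{N^2}\le1/N$. Then the oscillation of $g_{N^2}$ is
at most $1/N$, and
\begin{equation}\label{E-end}
\Var_\mu(g_{N^2})\le N^{-2}\,.
\end{equation}

\begin{lemma}\label{L-env}
For $1\le T\le N^2$ and $s\in[T,2T]$,
\begin{equation*}
\abs{D_zg_s}\le C\,T^{-n/2}
\exp\bigl(-\abs{x-x_0}/T-\abs{y-y_0}/\sqrt{T}\,\bigr)\,.
\end{equation*}
\end{lemma}

\begin{proof}
Every ring of a transversal clock next to the discrepancy moves it, whatever the
configuration. Hence, until it is removed, its transversal coordinate is a simple
random walk with rate $\kappa$ in each direction. The number of its longitudinal
steps is dominated by an independent Poisson process of rate $2(p+q)$. The
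exponential Chebyshev inequality with parameter $1/T$ gives the factor
$C\exp(-\abs{x-x_0}/T)$. On $\ZZ^n$ the transition probability of the walk at time
$s$ is at most $CT^{-n/2}\exp(-2\abs{y}/\sqrt T)$. Summing over periodic images,
and using $\sqrt T\le N$, gives the other factor.
\end{proof}

A jump changes $g_s$ by at most two differences of this kind. Therefore
$\cD(g_s)\le CT^{1-n/2}$, and \eqref{E-mart} is at most $CT^{2-n/2}$. This proves
\eqref{E-key} when $n\ge5$, that is, when $d\ge6$. Five autonomous coordinates
play a similar role for random walks in random environment in \cite{BSZ}. For
$d=4,5$ we must show that the two differences nearly cancel.

\subsection{Notation and background}\label{S3.3}

Fix $T\in[1,N^2]$ and $s\in[T,2T]$, and set
\begin{equation*}
g\df T^{n/4}g_s\,,\qquad\psi_z\df D_zg\,,\qquad\Theta_z\df\psi_z^2\,.
\end{equation*}
Note that $\psi_z(\eta)=0$ if $\eta(z)=0$. Let $a_z$ be $T^{n/4}$ times the bound
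in Lemma~\ref{L-env}. Then $\abs{\psi_z}\le a_z$, and
\begin{equation}\label{E-a}
\sup_x\sum_ya_{(x,y)}^2\le C\,,\qquad\sum_za_z^2\le CT\,,\qquad
a_w\le Ca_z\quad\text{if }\abs{w-z}\le\sqrt T\,.
\end{equation}

We write $\Exp$ for expectation under $\mu$, and $\norm{\cdot}$ for the norm of
$L^2(\mu)$. For a bond $b$, let $\pi_b$ be the transposition of its endpoints,
acting on sites and on configurations. Define
\begin{equation*}
\nabla_b\psi_w\df\psi_{\pi_bw}\circ\pi_b-\psi_w\,,\qquad
\sigma(b,w)\df\norm{\nabla_b\psi_w}\,,\qquad
\cE\df\sum_{b,w}\sigma(b,w)^2\,,
\end{equation*}
and define $\nabla_b\Theta_w$ in the same way. If $w$ is the only occupied
endpoint of $b$, then $\nabla_b\psi_w=g\circ\pi_b-g$. The reservoirs act on two
layers only, so by \eqref{E-a},
\begin{equation}\label{E-DE}
\cD(g)\le C\cE+C\,.
\end{equation}

\subsection{Some facts on entropy production}

We use the entropy method of \cite{GPV} in the following form. For a bond $b$ and
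a self-avoiding path $\omega$ let
\begin{equation*}
\hh_b^2\df\sum_\eta\Bigl(\sqrt{\mu(\pi_b\eta)}-\sqrt{\mu(\eta)}\Bigr)^2\,,
\qquad\hh(\omega)\df2\sum_{b\in\omega}\hh_b\,.
\end{equation*}
Suppose that $\omega$ has $k$ bonds. The transposition $\pi$ of its endpoints is
obtained by applying $\pi_{b_1},\dotsc,\pi_{b_{2k-1}}$ in turn, where the bonds
$b_j$ run along the path and back. For a site $w$ put $w_0\df w$ and
$w_j\df\pi_{b_j}w_{j-1}$. Sums over translates of a bond or path are always
restricted to translates lying in $\Lambda$.

\begin{lemma}\label{L-ent}
For every function $\Phi$ and every site $w$,
\begin{gather}
\sum_x\hh_{b+xe}^2\le C\,,\qquad\sum_za_z^2\,\hh(z+\omega)^2\le Ck^2\,,
\label{E-h}\\
\abs{\Exp[\Phi\circ\pi]-\Exp[\Phi]}
\le2\hh(\omega)\norm{\Phi}+\hh(\omega)^2\norm{\Phi}_\infty\,,\label{E-swap}\\
\norm{\psi_{\pi w}\circ\pi-\psi_w}
\le\sum_{j=1}^{2k-1}\sigma(b_j,w_{j-1})+(a_w+a_{\pi w})\,\hh(\omega)\,.
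\label{E-path}
\end{gather}
\end{lemma}

\begin{proof}
Since $\Exp[\cL\log\mu]=0$ and
$\alpha\log(\beta/\alpha)\le\beta-\alpha-(\sqrt\beta-\sqrt\alpha)^2$, we have
\begin{equation*}
\kappa_0\sum_b\hh_b^2\le\sum_{\eta,\zeta}c(\eta,\zeta)
\bigl(\mu(\zeta)-\mu(\eta)\bigr)\,.
\end{equation*}
On the right, a transversal bond contributes $0$, a longitudinal bond contributes
$\gamma(u_\mu(x+1)-u_\mu(x))$, and a boundary site contributes at most $p$. The
total is at most $3pN^n$. As $\hh_b$ is invariant under transversal shifts, the
first bound in \eqref{E-h} follows. The second follows from the first and
\eqref{E-a}.

Let $\eta_0\df\eta$, $\eta_j\df\pi_{b_j}\eta_{j-1}$, and
$R(\eta)\df\sum_j\abs{\sqrt{\mu(\eta_j)}-\sqrt{\mu(\eta_{j-1})}}$. Each map
$\eta\mapsto\eta_j$ is a bijection, so $\sum_\eta R(\eta)^2\le\hh(\omega)^2$.
Since $\abs{\mu(\pi\eta)-\mu(\eta)}\le2\sqrt{\mu(\eta)}\,R(\eta)+R(\eta)^2$, we
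obtain \eqref{E-swap}. Also
$\sqrt{\mu(\eta)}\le\min_j\sqrt{\mu(\eta_j)}+R(\eta)$, and therefore
\begin{equation*}
\sqrt{\mu(\eta)}\;\abs{\psi_{\pi w}(\pi\eta)-\psi_w(\eta)}
\le\sum_j\sqrt{\mu(\eta_{j-1})}\;\abs{\nabla_{b_j}\psi_{w_{j-1}}(\eta_{j-1})}
+(a_w+a_{\pi w})R(\eta)\,.
\end{equation*}
Taking $\ell^2$ norms in $\eta$ gives \eqref{E-path}.
\end{proof}

\section{Main results}\label{S4}

\subsection{Proof of Theorem~\ref{Tmain}}

Three lemmas are needed to extend \eqref{E-key} to $d=4,5$. The first is a
computation in the manner of Bakry and \'Emery \cite{BE}. Let $b_z\df\{z,z'\}$ and
\begin{equation*}
\Gamma(s)\df\sum_z\Exp[\psi_z^2]\,,\qquad
\cX\df\sum_{z:\,x<L}\Exp\bigl[\eta(z')\,\nabla_{b_z}\Theta_z\bigr]\,.
\end{equation*}

\begin{lemma}\label{L-BE}
We have $-\Gamma'(s)\ge\kappa_0\cE+\gamma\cX$.
\end{lemma}

\begin{proof}
By stationarity,
$-\Gamma'=\sum_w\Exp\bigl[\cL(\psi_w^2)-2\psi_wD_w\cL g\bigr]$. We split $\cL$
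into the parts that belong to single bonds and to single boundary sites.

Let $b=b_z$. If $w\notin b$, then $D_w$ commutes with $\cL_b$, and the integrand is
at least $q(\nabla_b\psi_w)^2$. For the two terms with $w\in b$, freeze the other
sites. Write $g_{ij}$ for the value of $g$ when $(\eta(z),\eta(z'))=(i,j)$, and let
$\delta\df g_{01}-g_{10}$. Then $\cL_bg$ equals $p\delta$ on the pattern $10$,
$-q\delta$ on $01$, and $0$ otherwise. The sum of the two terms is $0$ on $00$,
$p\delta^2$ on $10$, and $q\delta^2$ on $01$. On $11$ we have
$\delta=\psi_{z'}-\psi_z$, and the sum is
\begin{equation*}
-2q\delta\psi_z+2p\delta\psi_{z'}=(p+q)\delta^2+\gamma(\psi_{z'}^2-\psi_z^2)\,.
\end{equation*}
On the patterns $00,10,01,11$, the quantity $\sum_{w\in b}(\nabla_b\psi_w)^2$ is
$0,\delta^2,\delta^2,2\delta^2$, respectively. Hence $b$ contributes at least
$q\sum_w\sigma(b,w)^2+\gamma\Exp[\eta(z')\nabla_b\Theta_z]$. The same computation
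with $p=q=\kappa$ applies to transversal bonds.

Finally, let a boundary site $z$ be filled at rate $\alpha$ and emptied at rate
$\beta$. The terms with $w\ne z$ are again nonnegative. Let $G$ be the difference
of the values of $g$ with $z$ full and empty. The term $w=z$ equals $\alpha G^2$ if
$\eta(z)=0$, and $(2\alpha+\beta)G^2$ if $\eta(z)=1$.
\end{proof}

Next we replace $\eta(z')$ in $\cX$ by block averages. Bounding the asymmetric
part of the generator by the symmetric part, with the help of transience, goes
back to Landim and Yau \cite{LY}. Flows are used for such replacements in
\cite{JM}, and the flow below is that of \cite{LP}.

In the next two lemmas $T$ exceeds a sufficiently large constant. Let
\begin{equation*}
\ell\df\lceil T^{1/5}\rceil\,,\qquad
B\df\{v\in\ZZ_+^d:1\le\abs{v}_1\le\ell\}\,,\qquad
I\df\{z\in\Lambda:\abs{x}\le L-3\ell\}\,.
\end{equation*}
Let $m_z^+$ and $m_z^-$ be the averages of $\eta$ over $z'+B$ and $z-B$,
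respectively. Neither depends on $\eta(z)$ or $\eta(z')$. Set
\begin{equation*}
\cX^\pm\df\sum_{z\in I}\Exp\bigl[m_z^\pm(\Theta_{z'}-\Theta_z)\bigr]\,.
\end{equation*}

\begin{lemma}\label{L-rep}
We have $\abs{\cX-\cX^+-\cX^-}\le\frac78\cE+C\ell\,\cE^{1/2}+C\ell^2$.
\end{lemma}

\begin{proof}
Consider the path from the origin that steps from $v$ to $v+e_i$ with probability
$(v_i+1)/(\abs{v}_1+d)$. This is P\'olya's urn. After $k$ steps it is uniform on
the $N_k=\binom{k+d-1}{d-1}$ points of $\ZZ^d_+$ with $\abs{v}_1=k$. Stop it at an
independent time that equals $k\in\{1,\dotsc,\ell\}$ with probability proportional
to $N_k$. The resulting path $\omega$ ends at a uniform point $v$ of $B$. If
$\theta_b$ is the probability that it uses the bond $b$, then, since $d\ge4$,
\begin{equation}\label{E-fl}
\sum_b\theta_b^2\le\frac1d+\sum_{k\ge1}\frac1{N_k}\le\frac14+\frac12
<\Bigl(\frac78\Bigr)^2\,.
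\end{equation}

By \eqref{E-a}, the sites outside $I$ contribute at most $C\ell$ to $\cX$. For
$z\in I$ put $b=b_z$, $w=z'+v$ and $\hh=\hh(z'+\omega)$, and let $\pi$ exchange
$z'$ and $w$. We write
\begin{equation*}
\eta(z')\nabla_b\Theta_z=\Phi+\eta(w)\nabla_b\Theta_z\,,\qquad
\Phi\df\bigl(\eta(z')-\eta(w)\bigr)\nabla_b\Theta_z\,.
\end{equation*}
Call a term \emph{negligible} if its absolute value, averaged over $\omega$ and
summed over $z\in I$, is at most $C\ell\,\cE^{1/2}+C\ell^2$. By \eqref{E-h} and the
Cauchy--Schwarz inequality, $a_z\hh\,\sigma(b,z)$, $a_z\hh\,\sigma(b,w)$ and
$a_z^2\hh^2$ are negligible. So is $a_z\sigma(b,w)$, because
\begin{equation*}
\sum_z\frac{a_z}{\abs{B}}\sum_{w\in z'+B}\sigma(b_z,w)
\le C\,T^{1/2}\abs{B}^{-1/2}\cE^{1/2}\le C\ell\,\cE^{1/2}\,.
\end{equation*}

We first estimate $\Exp[\Phi]$. Let $\delta\df\nabla_b\psi_z$, so that
$\nabla_b\Theta_z=\delta(2\psi_z+\delta)$. With $\hat\delta\df\delta\circ\pi$ and
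$\hat\psi\df\psi_z\circ\pi$, we have
\begin{equation*}
\Phi+\Phi\circ\pi=\bigl(\eta(z')-\eta(w)\bigr)
\bigl[2\delta(\psi_z-\hat\psi)
+(\delta-\hat\delta)(2\hat\psi+\delta+\hat\delta)\bigr]\,.
\end{equation*}
This vanishes unless $z$ and exactly one of $z'$, $w$ are occupied. Freeze the
other sites, and index $g$ by the occupied sites among $z,z',w$. In the two
relevant configurations, $\delta$ takes the values $g(z',w)-g(z,w)$ and
$g(z')-g(z)$. Their difference is the value of $\nabla_b\psi_w$ when $z$ and $w$
are occupied. Consequently,
\begin{equation*}
\abs{\Phi+\Phi\circ\pi}\le2\abs{\delta}\,\abs{\psi_z-\hat\psi}
+Ca_z\bigl(\abs{\nabla_b\psi_w}+\abs{\nabla_b\psi_w}\circ\pi\bigr)\,.
\end{equation*}
Apply \eqref{E-swap} to $\Phi$ and to $\abs{\nabla_b\psi_w}$. It follows that
$\abs{\Exp[\Phi]}\le\sigma(b,z)\norm{\psi_z-\hat\psi}$, up to negligible terms. The
path $z'+\omega$ avoids $z$, so \eqref{E-path} gives
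\begin{equation*}
\norm{\psi_z-\hat\psi}\le2\sum_{\tilde b\in z'+\omega}\sigma(\tilde b,z)+2a_z\hh\,.
\end{equation*}
The last term makes a negligible contribution. By \eqref{E-fl}, the average over
$\omega$ of what remains is at most
\begin{equation*}
2\cdot\tfrac78\,\sigma(b,z)\Bigl(\sum_{\tilde b\ne b}\sigma(\tilde b,z)^2\Bigr)^{1/2}
\le\tfrac78\sum_{\tilde b}\sigma(\tilde b,z)^2\,,
\end{equation*}
and the sum of this over $z$ is at most $\frac78\cE$.

For the other term, let
$V\df\eta(w)\Theta_{z'}-\eta(z')\Theta_w=\eta(z')\eta(w)(\Theta_{z'}-\Theta_w)$.
Expanding the definitions gives
\begin{equation}\label{E-id}
\eta(w)\nabla_b\Theta_z=\eta(w)(\Theta_{z'}-\Theta_z)
+\bigl(\eta(z)-\eta(z')\bigr)\Theta_w
+\eta(z)\nabla_b\Theta_w+(V\circ\pi_b-V)\,.
\end{equation}
The expectation of the third term is at most $Ca_z\sigma(b,w)$ in absolute value,
hence negligible. Where $V\ne0$ we have $\pi\eta=\eta$, so
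$\norm{V}\le Ca_z\norm{\psi_w\circ\pi-\psi_{z'}}$. For fixed $\omega$,
\eqref{E-path} and \eqref{E-h} give
$\sum_z\norm{\psi_w\circ\pi-\psi_{z'}}^2\le C\ell^2(\cE+1)$. By \eqref{E-swap} for
the bond $b$, the expectation of the fourth term is negligible as well.

After taking expectations, averaging and summing, the first term in \eqref{E-id}
gives $\cX^+$. In the second we use $w$ as the summation variable. Up to an error
$C\ell$ from the change of range, it gives
$\sum_{w\in I}\Exp[(m^-_{w-e}-m^-_w)\Theta_w]$. Summation by parts turns this into
$\cX^-$, up to an error $C$.
\end{proof}

To estimate $\cX^\pm$, we use \eqref{E-Jb} to show that most block averages are
close to $\rho$ or to $1-\rho$.

\begin{lemma}\label{L-block}
We have $\abs{\cX^\pm}\le C\,T^{6/25}\cE^{1/2}+C\,T^{12/25}$.
\end{lemma}

\begin{proof}
Let $m_z$ denote either average, and let
$\Delta(\alpha)\df\min\{\abs{\alpha-\rho},\abs{\alpha-1+\rho}\}$. We claim that
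\begin{gather}
\sum_{z\in I}a_z^2\Exp\bigl[\Delta(m_z)+\Delta(m_{z'})\bigr]\le C\,T^{7/10}\,,
\label{E-M}\\
\sum_{z\in I}a_z^2\,\norm{m_{z'}-m_z}^2\le C\,.\label{E-G}
\end{gather}

Let $w\ne\tilde w$ be sites of the block. Exchange $\tilde w$ and $w'$ along a path
of at most $2\ell+1$ bonds whose shape depends only on $\tilde w-w$. By
\eqref{E-J}, \eqref{E-Jb} and \eqref{E-swap},
\begin{equation*}
\Exp\bigl[\eta(w)(1-\eta(\tilde w))\bigr]\le\rho(1-\rho)+C(\hh+\hh^2)\,,
\end{equation*}
where $\hh$ is the sum of $\hh_{b_w}$ and the value of $\hh(\cdot)$ on that path.
For $w=\tilde w$ the left side is zero. Let
\begin{equation*}
P_z\df m_z(1-m_z)-\rho(1-\rho)=(m_z-\rho)(1-\rho-m_z)\,.
\end{equation*}
Averaging over $w,\tilde w$ and using \eqref{E-a} and \eqref{E-h}, we obtain
$\sum_za_z^2\Exp[P_z]\le C(\ell\,T^{1/2}+\ell^2)$. The negative part of $P_z$ is at
most the distance from $m_z$ to $[\rho,1-\rho]$. By \eqref{E-sand}, its expectation
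is at most $\abs{B}^{-1/2}\le C\ell^{-2}$. Hence
$\sum_za_z^2\Exp\abs{P_z}\le CT^{7/10}$. Since
$\abs{P_z}\ge(\frac12-\rho)\Delta(m_z)$, and the same argument applies to $m_{z'}$,
this proves \eqref{E-M}.

The block consists of $K\le C\abs{B}/\ell$ segments parallel to $e$. Thus
\begin{equation*}
G\df m_{z'}-m_z=\abs{B}^{-1}\sum_{i=1}^K\zeta_i\,,
\end{equation*}
where each $\zeta_i$ is the difference of the values of $\eta$ at the ends of a
longitudinal path $\omega_i$ of at most $\ell+1$ bonds, and these $2K$ sites are
distinct. If $\pi_i$ exchanges the ends of $\omega_i$, then
$\zeta_iG+(\zeta_iG)\circ\pi_i=2\zeta_i^2/\abs{B}$. Since $\abs{G}\le C/\ell$,
\eqref{E-swap} yields
\begin{equation*}
\norm{G}^2\le\frac1{\abs{B}}\sum_{i=1}^K
\Bigl(\frac1{\abs{B}}+\hh(\omega_i)\norm{G}+\frac C\ell\,\hh(\omega_i)^2\Bigr)\,.
\end{equation*}
Therefore $\norm{G}^2\le C\ell^{-5}+C\ell^{-2}K^{-1}\sum_i\hh(\omega_i)^2$, and
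\eqref{E-G} follows from \eqref{E-a} and \eqref{E-h}.

Now let $\varepsilon\df T^{-13/50}$, and write
$\alpha=\Psi_0(\alpha)+\Psi_1(\alpha)$ for $\alpha\in[0,1]$, where
\begin{equation*}
\Psi_0(\alpha)\df\int_0^\alpha\Ind\{\Delta(\beta)\le\varepsilon\}\,\D\beta
\in[0,4\varepsilon]\,.
\end{equation*}
Since $m_z$ is invariant under $\pi_{b_z}$, applying \eqref{E-swap} to
$\Psi_0(m_z)\Theta_{z'}$ gives
\begin{equation*}
\bigl|\Exp[\Psi_0(m_z)(\Theta_{z'}-\Theta_z)]\bigr|
\le C\varepsilon\bigl(a_z\sigma(b_z,z)+a_z^2\hh_{b_z}+a_z^2\hh_{b_z}^2\bigr)\,.
\end{equation*}
The sum of this over $z$ is at most $C\varepsilon T^{1/2}(\cE^{1/2}+1)$, and
$\varepsilon T^{1/2}=T^{6/25}$.

In the part with $\Psi_1$ we sum by parts. Since $\abs{m_{z'}-m_z}\le C/\ell$ and
$T$ is large, $\Psi_1(m_{z'})=\Psi_1(m_z)$ unless
$\Delta(m_z)+\Delta(m_{z'})>\varepsilon$. By the Cauchy--Schwarz and Markov
inequalities, together with \eqref{E-M} and \eqref{E-G}, this part is at most
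\begin{equation*}
C+C\sum_{z\in I}a_z^2\Exp\bigl|\Psi_1(m_{z'})-\Psi_1(m_z)\bigr|
\le C\bigl(T^{7/10}/\varepsilon\bigr)^{1/2}=C\,T^{12/25}
\end{equation*}
in absolute value.
\end{proof}

We can now bound the reverse martingale uniformly in $L$.

\begin{theorem}\label{Tdecay}
For $1\le t\le N^2$ we have $\Var_{\mu_{L,r}}(S_L(t)F)\le C\,t^{-1/50}$.
\end{theorem}

\begin{proof}
It is enough to prove \eqref{E-key}. Indeed, one then sums \eqref{E-mart} over
$T=2^jt\le N^2$, and uses \eqref{E-end} and the fact that the variance is
nonincreasing. The case $d\ge6$ was treated in Section~\ref{S3.2}, and
\eqref{E-key} is trivial for bounded $T$.

Let $d\in\{4,5\}$. Lemmas~\ref{L-rep} and~\ref{L-block} and Young's inequality give
$\abs{\cX}\le\frac9{10}\cE+CT^{12/25}$. Since $\gamma\le\kappa_0$,
Lemma~\ref{L-BE} yields
\begin{equation*}
-\Gamma'(s)\ge\tfrac1{10}\kappa_0\,\cE-C\,T^{12/25}\,.
\end{equation*}
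Integrate over $[T,2T]$, and use $0\le\Gamma\le CT$ and \eqref{E-DE}. Recalling
that $g=T^{n/4}g_s$ and $n\ge3$, we obtain
\begin{equation*}
\int_T^{2T}\cD(g_s)\,\D s\le C\,T^{37/25-n/2}\le C\,T^{-1/50}\,.\qedhere
\end{equation*}
\end{proof}

It remains to pass to the limit and to apply Lemma~\ref{L-order}.

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Let $\mu$ be a weak limit of $\mu_{L_j,r_j}$, where $L_j\to\infty$ and
$r_j\to r\in(\rho,1-\rho)$. For fixed $t$ and local $F$, the clock construction
shows that $S_L(t)F-S(t)F\to0$ uniformly, and $S(t)F$ is continuous. Hence
$\mu\in\cI^\perp$, $\mu$ satisfies \eqref{E-sand}--\eqref{E-Jb}, and
\begin{equation}\label{E-mix}
\Var_{\tau^x\mu}(S(t)F)\le C_F\,t^{-1/50}\qquad\forall x\in\ZZ\,,\ t\ge1\,.
\end{equation}
If $\mu'\in\cI$ has a bounded density with respect to $\mu$, then
$\mu'(F)-\mu(F)=\mu'\bigl(S(t)F-\mu(F)\bigr)\to0$ by \eqref{E-mix}. Thus $\mu$ is
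extreme in $\cI$.

We next show that $\mu$ has ends. Let $\Phi$ be local and let $b$ be a bond. By
\eqref{E-h}, \eqref{E-swap} and Fatou's lemma,
\begin{equation}\label{E-l2}
\sum_x\bigl|\tau^x\mu(\Phi\circ\pi_b)-\tau^x\mu(\Phi)\bigr|^2<\infty\,.
\end{equation}
Every limit point of $\tau^x\mu$ as $\abs{x}\to\infty$ is therefore exchangeable.
By de Finetti's theorem it is a mixture of the $\nu_\alpha$. It inherits
\eqref{E-mix}. But under such a mixture the variance of $S(t)F$, for $F=\eta(0)$,
is at least the variance of $\alpha$. So the limit point is a single $\nu_\alpha$.
By \eqref{E-sand} and \eqref{E-Jb} we have $\alpha\in[\rho,1-\rho]$ and
$f(\alpha)\le f(\rho)$, whence $\alpha\in\{\rho,1-\rho\}$. Also
$u_\mu(x+1)-u_\mu(x)\to0$, by \eqref{E-l2}. It follows that $\mu$ has ends
$\alpha_\pm\in\{\rho,1-\rho\}$.

Apply Lemma~\ref{L-order}(b) with $\mu'=\nu_r$, which is extreme in $\cI^\perp$
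because it is ergodic under transversal shifts. Here
\begin{equation*}
\phi_\pm=\bigl(f(\rho)-f(r)\bigr)\,\Ind\{\alpha_\pm=1-\rho\}\,,
\qquad f(\rho)-f(r)<0\,.
\end{equation*}
Since $u_\mu(0)=r$ and $\mu\ne\nu_r$, we must have $\phi_->\phi_+$. This means that
$(\alpha_-,\alpha_+)=(\rho,1-\rho)$, so $\mu$ is a $\rho$-shock.

For any two $\rho$-shocks that are extreme in $\cI^\perp$ we have $\phi_\pm=0$.
They are therefore comparable, and they coincide if their densities in layer $0$
agree. Hence $\mu$ depends only on $r$. This proves the convergence of $\mu_{L,r}$,
assertions (i) and (iii), and the strict monotonicity of $r\mapsto\mu_r$. Since
$r_j$ was allowed to vary, it also proves continuity.

Finally, let $\mu'$ be any $\rho$-shock that is extreme in $\cI^\perp$. Comparing it
with $\nu_\rho$ and with $\nu_{1-\rho}$, we again have $\phi_\pm=0$. In view of its
ends, Lemma~\ref{L-order}(b) gives $\rho<u_{\mu'}(0)<1-\rho$. Thus $\mu'=\mu_r$
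with $r=u_{\mu'}(0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{Tconv}}

Write $u_r\df u_{\mu_r}$ and $W\df u_{r_2}-u_{r_1}\ge0$. By
Theorem~\ref{Tmain}(ii), $\tau^k\mu_{r_1}$ is the member of the family with
parameter $u_{r_1}(k)$, which exceeds $r_2$ for large $k$. For such $k$,
\begin{equation*}
\sum_xW(x)\le\sum_x\bigl(u_{r_1}(x+k)-u_{r_1}(x)\bigr)=k(1-2\rho)<\infty\,.
\end{equation*}
This applies to any pair of parameters. By dominated convergence, the function
$r\mapsto\sum_x(u_{\mu^0}(x)-u_r(x))$ is finite, continuous and strictly
decreasing. It therefore has a unique zero $r$, which lies in $[r_1,r_2]$.

Couple each of $\eta_0\sim\mu^0$ and $\xi_0\sim\mu_r$ so that it lies above a common
configuration of law $\mu_{r_1}$. By averaging, the joint law may be taken invariant
under transversal shifts. Run the coupled process, and let
$\zeta_t\df\eta_t-\xi_t$. By monotonicity,
\begin{equation}\label{E-tight}
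\Exp\abs{\zeta_t(x,y)}\le2W(x)\qquad\forall t\ge0\,.
\end{equation}
The mean number of discrepancies per column,
$A(t)\df\sum_x\Exp\abs{\zeta_t(x,0)}$, is nonincreasing. It suffices to show that it
tends to zero.

Let $P_s(y)$ be the transition probability of the transversal random walk from $0$
to $y$, and let
\begin{equation*}
H_s(\zeta)\df\sum_{x,y}P_s(y)\,\zeta(x,y)\,.
\end{equation*}
Longitudinal jumps conserve column sums, and the transversal part of the generator
acts on these sums as the generator of the walk. Hence $H_{s+t-v}(\zeta_v)$,
$0\le v\le t$, is a martingale. To justify this, first restrict the sum to
$\abs{x}\le K$; the boundary terms vanish as $K\to\infty$, by \eqref{E-tight}.
Estimating the quadratic variation with \eqref{E-tight}, we get for $s\ge1$
\begin{equation}\label{E-H}
\Exp\Bigl[\bigl(H_s(\zeta_t)-H_{s+t}(\zeta_0)\bigr)^2\Bigr]
\le C'\int_s^\infty\sum_{\abs{y-\tilde y}=1}
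\bigl(P_v(y)-P_v(\tilde y)\bigr)^2\,\D v\le C's^{-n/2}\,.
\end{equation}
Here $C'$ denotes constants that may also depend on $r_1$ and $r_2$.

We claim that $H_s(\zeta_0)\to0$ in $L^1$ as $s\to\infty$. For each $x$, the mean
ergodic theorem gives $\sum_yP_s(y)\eta_0(x,y)\to u_{\mu^0}(x)$ in $L^2$. Similarly
$\sum_yP_s(y)\xi_0(x,y)\to u_r(x)$. To see this, replace $\xi_0$ by $\xi_t$, which
has the same law, and condition on $\xi_0$. The conditional mean has variance at most
$Ct^{-1/50}$, by \eqref{E-mix}. For fixed $t$, the conditional variance tends to zero
as $s\to\infty$, because the conditional covariance of two sites tends to zero with
their distance, uniformly in $\xi_0$. The claim now follows from \eqref{E-tight} and
the choice of $r$.

Let $\tilde\mu$ be a limit of time averages of the law of $(\eta_t,\xi_t)$. It is
stationary, it is invariant under transversal shifts, and it satisfies
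\eqref{E-tight}. Thus $\phi(\pm\infty)=0$, and by Lemma~\ref{L-order}(a), $\zeta$ has
a constant sign $\tilde\mu$-a.s. By \eqref{E-tight}, the sums defining $A$ and $H_s$
converge in $L^1$ uniformly in time, so we may pass to the limit in them. Using
\eqref{E-H} and the claim, we obtain
\begin{equation*}
\lim_{t\to\infty}A(t)=\int\sum_x\abs{\zeta(x,0)}\,\D\tilde\mu
=\int\abs{H_s(\zeta)}\,\D\tilde\mu\le C's^{-n/4}\,.
\end{equation*}
Letting $s\to\infty$ completes the proof.\qed

\section{Conclusions}\label{S5}

For $d\ge4$, the asymmetric exclusion process can hold a shock at a fixed location
while a positive current flows through it. Its inhomogeneous extremal stationary
measures are therefore not exhausted by profile measures. Several questions are left
open.
\begin{enumerate}
\item
Remark~\ref{R-dim} suggests that there are no $\rho$-shocks for $d=2,3$, and that the
condition $p-q\le\min\{q,\kappa\}$ is unnecessary for $d=4,5$. That condition is used
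only to absorb the term $\frac9{10}\gamma\cE$ in the proof of Theorem~\ref{Tdecay}.
\item
Lemma~\ref{L-env} relies on the symmetry of the transversal jumps. A drift in a
general direction calls for a substitute. Tilted shocks, and question (BL1), are not
treated here.
\item
We have not estimated the rate at which $u_r(x)$ approaches its limits, nor proved
convergence from a product step profile, which Theorem~\ref{Tconv} does not cover.
\end{enumerate}

\end{document}
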